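\documentclass{amsart}

\usepackage[hidelinks]{hyperref}
\usepackage{mathrsfs}
\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathscr P}
\newcommand{\cV}{\mathscr V}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfd}{\mathsf d}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\defl}{\mathrel{\mathop:}=}

\begin{document}

\title[Rigidity of isometric immersions below the exponent $2/3$]{Defect currents and rigidity of $C^{1,\alpha}$ isometric immersions below the exponent $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The round sphere $S^n$ has many isometric immersions into $\mathbb R^{n+1}$ of class $C^{1,\alpha}$ if $\alpha$ is small. Rigidity is classical for $\alpha>2/3$ and is conjectured for $\alpha>1/2$. We prove rigidity for
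\[
\alpha>\frac{m+1}{2m+1}\ ,\qquad m=\lfloor n/2\rfloor\ ,\quad n\geq 3\ .
\]
This lowers the exponent $2/3$ in every dimension $n\geq4$, and it shows that every $\alpha>1/2$ is a rigid exponent once $n$ is large. The result is local and holds for all hypersurfaces with definite second fundamental form. It follows from a theorem asserting that $C^{1,\alpha}$ isometric immersions of codimension one are smooth when the curvature is sufficiently nondegenerate. As an application, no open subset of hyperbolic $n$-space admits such an immersion in the same range of exponents. For the proof we attach a finite sequence of fractal currents to the immersion and show by downward induction that all but the first vanish.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The rigidity problem}
Let $(M,g)$ be a smooth Riemannian manifold of dimension $n$. We study maps $X:M\to\R^{n+1}$ that are locally of class $C^{1,\alpha}$ and satisfy
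\[
\partial_iX\cdot\partial_jX=g_{ij}\ .
\]
By the theorem of Nash \cite{N} and Kuiper \cite{Kui}, every short immersion of a compact $M$ into $\R^{n+1}$ is a uniform limit of $C^1$ solutions. On the other hand, a $C^2$ isometric immersion of the round sphere is a rigid motion. It is a long-standing problem to locate the exponent $\alpha$ at which the behaviour changes. The value $1/2$ has been conjectured, see Gromov \cite{G2}, De Lellis and Sz\'ekelyhidi \cite{DS}, and De Lellis and Inauen \cite{DI}. Our first result proves the rigidity half of this conjecture up to an error of at most $\frac1{2n}$ in the exponent. Set
\[
\alpha_n\defl\frac{\lfloor n/2\rfloor+1}{2\lfloor n/2\rfloor+1}\leq\frac12+\frac1{2n}\ .
\]

\begin{thm}
\label{rigidity_thm}
Let $n\geq3$ and $\alpha>\alpha_n$. Assume that $M\subset\R^{n+1}$ is a smooth connected hypersurface with definite second fundamental form, for instance a connected open subset of $S^n$. Then every isometric immersion $M\to\R^{n+1}$ of class $C^{1,\alpha}$ is the restriction of an isometry of $\R^{n+1}$.
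\end{thm}

\noindent We have $\alpha_3=\frac23$, $\alpha_4=\alpha_5=\frac35$, $\alpha_6=\alpha_7=\frac47$, and so on. A given $\alpha>\frac12$ is covered in all dimensions $n\geq3$ with $n>\frac1{2\alpha-1}$.

\medskip

\noindent The closest earlier result is due to Borisov \cite{B1,B2}, who proved rigidity of positively curved closed surfaces for $\alpha>\frac23$. Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} gave a short proof, which expresses the Brouwer degree of the Gauss map through the curvature. Flat surfaces are treated for the same exponents in \cite{DP}. Behr and Olbermann \cite{BO} extended the degree formula to even dimensions $n$ for $\alpha>\frac n{n+1}$. Newell and Nguyen \cite{NN} obtain the Gauss equation at the exponent $\frac12$ under the additional hypothesis that the derivative has bounded variation. In the opposite direction, the Nash--Kuiper theorem has been extended to small positive exponents, see \cite{CDS,DIS,CHI}. For surfaces it holds locally for all $\alpha<\frac13$ by \cite{CHI}. The exponent $\frac12$ is known to be critical for a different property, namely preservation of the Levi-Civita connection in high codimension \cite{DI,CI}. To our knowledge, Theorem~\ref{rigidity_thm} is the first rigidity theorem for the sphere, in any dimension, that assumes only $C^{1,\alpha}$ regularity with some $\alpha<\frac23$.

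\medskip

\noindent We do not reach the exponent $\frac12$ in any fixed dimension, and we obtain nothing below $\frac23$ for $n=2$ and $n=3$.

\subsection{Smoothness of isometric immersions}
Theorem~\ref{rigidity_thm} is derived from a regularity theorem whose hypotheses are pointwise conditions on the curvature tensor $R$. As in \cite{Th,Kul} we view $R$ as a double form, that is, as an element of $\Lambda^2\otimes\Lambda^2$, and we form its powers $R^q\in\Lambda^{2q}\otimes\Lambda^{2q}$ by taking exterior products in both factors. We say that $R$ is \textbf{of Gauss type} with respect to a symmetric bilinear form $k$ if
\[
R(a,b,c,d)=\pm\bigl(k(a,c)k(b,d)-k(a,d)k(b,c)\bigr)
\]
for a fixed choice of sign.

\begin{thm}
\label{regularity_thm}
Let $m\geq1$ be an integer and $\alpha>\frac{m+1}{2m+1}$. Assume that at each point of $(M,g)$ at least one of the following holds:
\begin{enumerate}[$\quad$(a)]
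	\item The restriction of $R^{2m-1}$ to every tangent hyperplane is nonzero.
	\item $R$ is of Gauss type with $\rank k\geq2m+1$.
	\item $R$ is of Gauss type with $k$ semidefinite and $\rank k\geq2m\geq4$.
\end{enumerate}
Then every isometric immersion $M\to\R^{n+1}$ of class $C^{1,\alpha}$ is smooth.
\end{thm}

\noindent No smooth immersion is assumed to exist, and $k$ need not depend continuously on the point. The theorem therefore also gives local obstructions.

\begin{cor}
\label{obstruction_cor}
Let $n\geq3$.
\begin{enumerate}
	\item If $\alpha>\alpha_n$, then the short embedding $x\mapsto x/2$ of $S^n$ is not a uniform limit of $C^{1,\alpha}$ isometric immersions into $\R^{n+1}$. In particular, there is no $\alpha>\frac12$ for which the Nash--Kuiper theorem holds in $C^{1,\alpha}$ in all dimensions.
	\item If $\alpha>\alpha_n$, then no nonempty open subset of hyperbolic $n$-space has a $C^{1,\alpha}$ isometric immersion into $\R^{n+1}$.
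	\item Let $n\geq4m-1$ and $\alpha>\frac{m+1}{2m+1}$. If the curvature operator of $M$ is positive definite, then all $C^{1,\alpha}$ isometric immersions $M\to\R^{n+1}$ are smooth. If it is negative definite, then there are none.
\end{enumerate}
\end{cor}

\subsection{Defect currents}
One convergence step parallels Z\"ust's work on fractal currents \cite{Z2}. There a current of possibly infinite mass is written as $\sum_kR_k+\partial S_k$ with geometric bounds on the pieces. This decomposition allows the current to act on H\"older functions \cite[Definition~4.1, Theorem~4.5]{Z2}. Moreover, the mass of a push forward at scale $t$ is governed by the \emph{sum} of the H\"older exponents of the coordinates, which may be different \cite[Section~5]{Z2}, see also \cite{Z1}. Both principles have analogues for the moving frame of $X$.

\medskip

\noindent Mollify $X$ at scale $t$. The second fundamental form $h$ of the resulting hypersurface has size $t^{\alpha-1}$, while its connection differs from that of $g$ by a form $\theta$ of size $t^{2\alpha-1}$. Thus the frame has exponent $\alpha$ in the normal direction and behaves as if it had exponent $2\alpha$ in the tangential directions. For a tangent vector $Y$ consider the $j$-forms
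\[
A_j=\frac1{(j-1)!}\,h_Y\wedge\theta_Y^{\,j-1}\ ,\qquad |A_j|\leq Ct^{(2j-1)\alpha-j}\ .
\]
Each family $A_j$ has a decomposition of the kind described above and converges to a current $T_j$. The first of these is the second fundamental form of $X$. The others vanish for smooth $X$, and we call them \textbf{defect currents}. The size estimate gives $T_2=0$ if $\alpha>\frac23$, which is the classical threshold. For smaller $\alpha>\frac12$ it gives $T_j=0$ only for large $j$.

\medskip

\noindent Our main observation is that curvature propagates this vanishing downwards. The exterior derivative of $T_{j+1}$ contains the product of $T_j$ with the curvature. Together with two Bianchi identities, this makes the highest nonzero defect the solution of an elliptic system, so it is a H\"older function. It then serves as the coefficient of a second elliptic system, satisfied by the Gauss map. Hence $X$ is $C^2$ wherever the highest defect is nonzero, which is absurd.

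\medskip

\noindent The estimates for $h$ and $\theta$ are a quantitative form of Borisov's theorem on parallel transport \cite{B1}. They are essentially those of \cite{CDS}, where the commutator estimate of Constantin, E and Titi \cite{CET} is used. Gaining smallness from a product of many small one-forms is an idea familiar from the work of Gromov \cite{G1} and Pansu \cite{P} on H\"older maps into Carnot groups.

\subsection{Structure of the paper}
Section~\ref{prelim_sec} collects the facts on H\"older spaces that we need and fixes the notation for double forms. In Section~\ref{defect_sec} we construct the currents $T_j$ and derive the identities they satisfy. This part holds for every metric and every $\alpha>\frac12$. Section~\ref{algebra_sec} is pure linear algebra and can be read without Section~\ref{defect_sec}. It is the only place where the form of the curvature conditions matters. The induction is carried out in Section~\ref{rigidity_sec}.

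\section{Preliminaries and notation}
\label{prelim_sec}

\noindent Repeated indices are summed from $1$ to $n$ unless we say otherwise. The symbol $\wedge$ is omitted from now on.

\subsection{H\"older spaces}
Let $(\Delta_\ell)_{\ell\geq0}$ be a Littlewood--Paley decomposition on $\R^n$. For $s\in\R$ the space $C^s(\R^n)$ consists of the tempered distributions $f$ with $\sup_\ell2^{\ell s}\|\Delta_\ell f\|_\infty<\infty$. For positive noninteger $s$ this is the usual H\"older space, and we only use it for noninteger $s$. If $U\subset\R^n$ is open, $C^s(U)$ denotes the corresponding \emph{local} space, and convergence is understood after multiplication by cutoff functions. We rely on two standard facts.

\begin{enumerate}[$\quad$(H1)]
	\item For $\beta\in\ ]\frac12,1[$, multiplication of smooth functions extends to a continuous bilinear map $C^\beta(U)\times C^{\beta-1}(U)\to C^{\beta-1}(U)$, see \cite[Theorems~2.82 and 2.85]{BCD}.
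	\item Let $L$ be a first order linear differential operator on $U$ with smooth matrix coefficients whose principal symbol is injective for all real $\zeta\neq0$. If $T$ is a distribution with $LT\in C^{s-1}(U)$, then $T\in C^s(U)$. If $LT=0$, then $T$ is smooth. This is elliptic regularity for $L^*L$, see \cite[Chapter~13, \S8]{T}.
\end{enumerate}
Mollifications converge in all spaces of lower exponent. Hence the product in (H1) is independent of $\beta$, commutes with affine changes of variables, and is the pointwise product if the second factor is continuous. For the same reason $f(f'T)=(ff')T$ and $d(ff')=f\,df'+f'\,df$ for $f,f'\in C^\beta(U)$ and $T\in C^{\beta-1}(U)$.

\medskip

\noindent We also need a version of (H2) with rough coefficients. It is a special case of the paradifferential regularity theory of Bony \cite{Bon}, and we give a direct proof.

\begin{lem}
\label{rough_lem}
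Let $\beta\in\ ]\frac12,1[$. Assume that $p\in C^\beta(U)$ is vector valued, that $a_1,\dots,a_n\in C^\beta(U)$ are matrix valued, and that $a_i\partial_ip=0$. If $\zeta_ia_i(x_0)$ is injective for all $\zeta\in\R^n\setminus\{0\}$, then $p$ is of class $C^{2\beta}$ near $x_0$.
\end{lem}

\begin{proof}
Using a cutoff, change the $a_i$ outside a small ball around $x_0$ so that they belong to $C^\beta(\R^n)$ and are uniformly close to $a_i(x_0)$. Then $a(x,\zeta)\defl\zeta_ia_i(x)$ is injective, uniformly for $x\in\R^n$ and $|\zeta|=1$. Let $u\defl\chi p$, where $\chi$ is a cutoff supported in that ball and equal to $1$ near $x_0$. Then $f\defl a_i\partial_iu=a_i(\partial_i\chi)p$ lies in $C^\beta(\R^n)$.

\medskip

\noindent For $\ell\geq1$ the operator $\Delta_\ell$ has a multiplier $\psi(2^{-\ell}\zeta)$ with $\psi$ supported in an annulus. Let $K_x$ be the inverse Fourier transform in $\zeta$ of $-\sqrt{-1}\,\psi\,(a^Ta)^{-1}a^T$, evaluated at $(x,\zeta)$. The kernels $K_x$ have mean zero and form a bounded set of Schwartz functions. With $K_{x,\ell}\defl2^{\ell n}K_x(2^\ell\,\cdot\,)$ we have $\Delta_\ell u=2^{-\ell}K_{x,\ell}*(a_i(x)\partial_iu)$ for each fixed $x$. Evaluation at $x$ gives
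\[
\Delta_\ell u(x)=2^{-\ell}(K_{x,\ell}*f)(x)+2^{-2\ell\beta}\bigl\langle\tilde a_i\partial_i\tilde u,K_x(-\,\cdot\,)\bigr\rangle\ ,
\]
where
\[
\tilde a_i(z)\defl2^{\ell\beta}\bigl(a_i(x)-a_i(x+2^{-\ell}z)\bigr)\ ,\qquad
\tilde u(z)\defl2^{\ell\beta}\bigl(u(x+2^{-\ell}z)-u(x)\bigr)\ .
\]
The first term is $O(2^{-\ell(1+\beta)})$. On a ball of fixed radius around $z_0\in\Z^n$, the $C^\beta$-norms of $\tilde a_i$ and $\tilde u$ are at most $C(1+|z_0|)$, with $C$ independent of $x$ and $\ell$. By (H1), a periodic partition of unity and the decay of $K_x$, the pairing in the second term is uniformly bounded. Hence $\|\Delta_\ell u\|_\infty\leq C2^{-2\ell\beta}$.
\end{proof}

\subsection{Limits of fractal type}
For a differential form $B$ on $\hat U\defl U\times\,]0,t_0]$ we write $B^t$ for its pullback to the slice $U\times\{t\}$, viewed as a form on $U$. The norm $|B|$ includes the components that contain $dt$. The next lemma is modelled on the decomposition in \cite[Definition~4.1]{Z2}, with uniform norms in place of masses.

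\begin{lem}
\label{limit_lem}
Let $0<\beta<\alpha<1$ and let $B$ be a smooth form on $\hat U$ with $|B|+|dB|\leq Ct^{\alpha-1}$. Then $B^t$ converges in $C^{\beta-1}(U)$ as $t\downarrow0$.
\end{lem}

\begin{proof}
The hypothesis survives multiplication by a cutoff, so we may assume that all $B^t$ are supported in a fixed compact subset of $U$. By Cartan's formula, for $0<\epsilon<\delta\leq t_0$,
\[
B^\delta-B^\epsilon=\int_\epsilon^\delta(\iota_{\partial_t}dB)^t\,dt+d\int_\epsilon^\delta(\iota_{\partial_t}B)^t\,dt\ .
\]
Both integrals are bounded by $C\delta^\alpha$. Therefore
\begin{equation}
\label{decomp_eq}
\|\Delta_\ell(B^\delta-B^\epsilon)\|_\infty\leq C2^\ell\delta^\alpha\ .
\end{equation}
Put $t_\ell\defl2^{-\ell}t_0$. If $\epsilon\geq t_\ell$, then $\|\Delta_\ell B^\epsilon\|_\infty\leq C2^{\ell(1-\alpha)}$ by the bound on $|B|$. If $\epsilon<t_\ell$, the same estimate follows from \eqref{decomp_eq} with $\delta=t_\ell$. Taking a weighted geometric mean of this estimate and \eqref{decomp_eq}, we get
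\[
\|\Delta_\ell(B^\delta-B^\epsilon)\|_\infty\leq C2^{\ell(1-\beta)}\delta^{\alpha-\beta}\ .
\]
So the family is Cauchy in $C^{\beta-1}$.
\end{proof}

\subsection{Frames and double forms}
\label{double_subsec}
Let $U$ be a coordinate ball with compact closure in a chart of $M$. Fix a smooth orthonormal frame $E_1,\dots,E_n$ near $\bar U$ with dual coframe $\sigma_1,\dots,\sigma_n$. The connection and curvature forms are antisymmetric in their indices and given by
\[
\nabla E_c=\omega_{ac}E_a\ ,\qquad d\sigma_a+\omega_{ac}\sigma_c=0\ ,\qquad\Omega_{ac}\defl d\omega_{ac}+\omega_{ae}\omega_{ec}\ .
\]
We adjoin to the algebra of differential forms $n$ commuting variables $Y_a$ and $n$ odd variables $\eta_a$. The $\eta_a$ anticommute with each other and with one-forms. The $Y_a$ are the coordinates of a tangent vector $Y=Y_aE_a$, and the $\eta_a$ are a second copy of the coframe. For a family of forms $r_a$ we abbreviate $r_Y\defl Y_ar_a$ and $r_\eta\defl r_a\eta_a$. We also set
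\[
\Omega_Y\defl Y_a\Omega_{ac}\eta_c\ ,\qquad R\defl\Omega_{ac}\eta_a\eta_c\ .
\]
Up to a constant factor, $R$ is the double form of the introduction. The \textbf{covariant exterior derivative} $D$ is the odd derivation that equals $d$ on forms and satisfies
\[
DY_a=-\omega_{ac}Y_c\ ,\qquad D\eta_a=-\omega_{ac}\eta_c\ .
\]
Then $D^2\eta_a=-\Omega_{ac}\eta_c$. Let $\iota_c\defl\partial/\partial\eta_c$, an odd derivation, and define
\[
\iota_Y\defl Y_c\iota_c\ ,\qquad\sfb\defl\sigma_c\iota_c\ ,\qquad\sfd\defl\sigma_c\frac\partial{\partial Y_c}\ .
\]
These three derivations act pointwise on $U$. Here $\sfb$ is even, and the other two are odd. At a point, they and the elements $\Omega_Y$, $R$ are given by the same formulas in any basis of the tangent space, orthonormal or not. Finally, $\cP_j$ is the finite dimensional space of elements at a point that are homogeneous of degree $j$ in $Y$, of degree $j$ in $\sigma$ and of degree $j-1$ in $\eta$.

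\section{Defect currents}
\label{defect_sec}

\noindent In this section $\frac12<\beta<\alpha<1$, and $X$ is a $C^{1,\alpha}$ isometric immersion of a neighbourhood of $\bar U$ into $\R^{n+1}$. Let $F^0:U\to\SO(n+1)$ be the frame whose first $n$ columns are $dX(E_1),\dots,dX(E_n)$. Forms on $U$ are pulled back to $\hat U$ without change of notation, and $t_0\leq1$ is small.

\subsection{Smoothing the frame}

\begin{lem}
\label{frame_lem}
There is a smooth map $F=(e_1,\dots,e_n,N):\hat U\to\SO(n+1)$ with $F^t\to F^0$ in $C^\beta(U)$ and the following properties.
\begin{enumerate}
	\item The one-forms $h_a$ and $\theta_{ac}=-\theta_{ca}$ on $\hat U$ defined by
	\begin{equation}
	\label{frame_eq}
	de_c=(\omega_{ac}+\theta_{ac})e_a+h_cN\ ,\qquad dN=-h_ae_a
	\end{equation}
	satisfy $|h_a|\leq Ct^{\alpha-1}$ and $|\theta_{ac}|\leq Ct^{2\alpha-1}$.
	\item On each slice there are one-forms $r_a$ with $|r_a|\leq Ct^{2\alpha}$ such that, for $\tau_a\defl\sigma_a+r_a$,
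	\begin{equation}
	\label{torsion_eq}
	h_a\tau_a=0\ ,\qquad\theta_{ac}\tau_c=-(dr_a+\omega_{ac}r_c)\ .
	\end{equation}
\end{enumerate}
The value $F(x,t)$ is given by a formula that does not involve $\alpha$ and depends only on $X$ in the ball of radius $t$ around $x$.
\end{lem}

\begin{proof}
For a smooth kernel $\kappa$ supported in the unit ball put $\kappa_t\defl t^{-n}\kappa(\cdot/t)$. Fix an even kernel $\rho$ of integral one and let $X_t\defl X*\rho_t$. Let $P$ be the matrix with columns $P_a\defl dX_t(E_a)$, as a function on $\hat U$. Then $|dX_t-dX|\leq Ct^\alpha$ and $|dP|\leq Ct^{\alpha-1}$. We claim that on $\hat U$
\begin{equation}
\label{connection_eq}
P_a\cdot dP_c=\omega_{ac}+O(t^{2\alpha-1})\ .
\end{equation}

\noindent Fix $x_0\in U$ and set $f_i(x)\defl\partial_iX(x_0)\cdot X(x)$. Since $X$ is isometric,
\begin{align*}
\epsilon_{ij}\defl\partial_jf_i+\partial_if_j&=g_{ij}+g_{ij}(x_0)-(\partial_iX-\partial_iX(x_0))\cdot(\partial_jX-\partial_jX(x_0))\\
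&=g_{ij}+g_{ij}(x_0)+O(|x-x_0|^{2\alpha})\ .
\end{align*}
In the sense of distributions, $2\partial_j\partial_lf_i=\partial_l\epsilon_{ij}+\partial_j\epsilon_{il}-\partial_i\epsilon_{jl}$. Convolve this with $\kappa_t$ and evaluate at $x_0$. Replacing $\partial_iX(x_0)$ by $\partial_iX_t(x_0)$ afterwards costs $O(t^\alpha t^{\alpha-1})$. As $x_0$ was arbitrary, we obtain
\begin{equation}
\label{christoffel_eq}
\partial_iX_t\cdot\partial_j\partial_l(X*\kappa_t)=\Gamma_{i,jl}\int\kappa+O(t^{2\alpha-1})\ ,
\end{equation}
where $\Gamma_{i,jl}$ are the Christoffel symbols of the first kind of $g$. The choice $\kappa=\rho$, together with $\partial_iX_t\cdot\partial_jX_t=g_{ij}+O(t^\alpha)$, gives the spatial components of \eqref{connection_eq}. Next, $\partial_tX_t=\partial_l(X*\kappa^l_t)$ with $\kappa^l(y)\defl-y_l\rho(y)$. These kernels have integral zero, so \eqref{christoffel_eq} gives the $dt$-component.

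\medskip

\noindent Since $\omega$ is antisymmetric, \eqref{connection_eq} implies $d(P^TP)=O(t^{2\alpha-1})$. Moreover $P^TP$ tends to the identity matrix $I$ as $t\downarrow0$. Integration in $t$ shows that $S\defl(P^TP)^{1/2}$ satisfies
\[
S-I=O(t^{2\alpha})\ ,\qquad dS=O(t^{2\alpha-1})\ .
\]
Define $(e_1,\dots,e_n)\defl PS^{-1}$ and complete this to a positive orthonormal frame by $N$. Then $F$ is a smooth function of $P$, which gives the convergence $F^t\to F^0$ and the bound on $h$. The bound on $\theta_{ac}=e_a\cdot de_c-\omega_{ac}$ follows from \eqref{connection_eq} and the estimates for $S$.

\medskip

\noindent On a slice we have $dX_t=e_a\tau_a$ with $\tau_a\defl S_{ac}\sigma_c$. The normal and tangential parts of $d(e_a\tau_a)=0$ read $h_a\tau_a=0$ and $d\tau_a+(\omega_{ac}+\theta_{ac})\tau_c=0$. Since $d\sigma_a+\omega_{ac}\sigma_c=0$, this is \eqref{torsion_eq}.
\end{proof}

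\subsection{Structure equations}
Set $\theta_{Yc}\defl Y_a\theta_{ac}$ and $\theta_Y\defl\theta_{Yc}\eta_c$. The element $\theta_Y$ is even. Define $A_0\defl0$ and
\[
A_j\defl\frac1{(j-1)!}\,h_Y\,\theta_Y^{\,j-1}\qquad\mbox{for }j\geq1\ .
\]
By Lemma~\ref{frame_lem}, the coefficients of $A_j$ with respect to $Y$ and $\eta$ satisfy
\begin{equation}
\label{size_eq}
|A_j|\leq Ct^{(2j-1)\alpha-j}\leq Ct^{\alpha-1}\ .
\end{equation}
The forms $A_j$ obey a closed system of equations.

\begin{lem}
\label{structure_lem}
On $\hat U$ it holds for all $j\geq1$ that
\begin{equation}
\label{structure_eq}
DA_j=-\Omega_YA_{j-1}+\frac\partial{\partial Y_c}\iota_cA_{j+1}\ .
\end{equation}
\end{lem}

\begin{proof}
Differentiating \eqref{frame_eq} gives the Codazzi and Gauss equations
\begin{align*}
dh_a+\omega_{ac}h_c&=-\theta_{ac}h_c\ ,\\
d\theta_{ac}+\omega_{ae}\theta_{ec}+\theta_{ae}\omega_{ec}&=h_ah_c-\Omega_{ac}-\theta_{ae}\theta_{ec}\ .
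\end{align*}
In terms of the odd derivation $\cV\defl\theta_{Yc}\,\partial/\partial Y_c$ they become
\[
(D+\cV)h_Y=0\ ,\qquad(D+\cV)\theta_Y=h_Yh_\eta-\Omega_Y\ .
\]
The elements $h_Y$ and $\Omega_Y$ are odd, and $h_Yh_Y=0$. So for $j\geq2$,
\[
(D+\cV)A_j=\frac1{(j-2)!}\,h_Y\Omega_Y\theta_Y^{\,j-2}=-\Omega_YA_{j-1}\ ,
\]
and the outer equality also holds for $j=1$. From $\iota_c\theta_Y=-\theta_{Yc}$ we get $\iota_cA_{j+1}=-\theta_{Yc}A_j$. Since $\partial\theta_{Yc}/\partial Y_c=\theta_{cc}=0$, it follows that $\frac\partial{\partial Y_c}\iota_cA_{j+1}=-\cV A_j$.
\end{proof}

\subsection{Passing to the limit}
By \eqref{size_eq} and \eqref{structure_eq} we have $|A_j|+|DA_j|\leq Ct^{\alpha-1}$. As $D$ and $d$ differ by smooth terms of order zero, Lemma~\ref{limit_lem} applies to the coefficients of $A_j$.

\begin{defi}
For $j\geq1$ let $T_j\defl\lim_{t\downarrow0}A_j^t$. This is an element of $C^{\beta-1}(U)$ with values in $\cP_j$. We set $T_0\defl0$ and write $T_1=Y_a\bar h_a$.
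\end{defi}

\noindent By (H1), any smooth function of $F^t$ times $A_j^t$ converges in $C^{\beta-1}(U)$ to the same function of $F^0$ times $T_j$. We use the letters $e_a$ and $N$ for the columns of $F^0$ too. Since $\theta^t\to0$ uniformly, \eqref{frame_eq} yields
\begin{equation}
\label{limitframe_eq}
de_c=\omega_{ac}e_a+\bar h_cN\ ,\qquad dN=-\bar h_ae_a\ ,\qquad\bar h_a=-e_a\cdot dN
\end{equation}
on $U$.

\begin{prop}
\label{defect_prop}
For $j\geq1$ the following statements hold:
\begin{enumerate}
	\item $DT_j=-\Omega_YT_{j-1}+\frac\partial{\partial Y_c}\iota_cT_{j+1}$.
	\item $\iota_YT_j=\sfb T_j=\sfd T_j=0$.
	\item $T_j=0$ if $(2j-1)\alpha>j$.
	\item If $j\geq2$ and $N$ is of class $C^1$ on an open set $U'\subset U$, then $T_j=0$ on $U'$.
\end{enumerate}
\end{prop}

\begin{proof}
Statement (1) is the limit of \eqref{structure_eq}, and (3) follows from \eqref{size_eq}.

\medskip

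\noindent (2): Antisymmetry of $\theta$ gives $\iota_Y\theta_Y=0$ and thus $\iota_YA_j=0$. For the other two identities we work on a slice. Let $\sfb_\tau$ and $\sfd_\tau$ be defined like $\sfb$ and $\sfd$ with $\tau_c$ in place of $\sigma_c$. The equations \eqref{torsion_eq} say that
\[
\sfd_\tau h_Y=0\ ,\qquad\sfb_\tau\theta_Y=-Dr_Y\ ,\qquad\sfd_\tau\theta_Y=-Dr_\eta\ .
\]
Hence
\begin{align*}
\sfb_\tau A_j&=-(Dr_Y)A_{j-1}=-D(r_YA_{j-1})-r_YDA_{j-1}\ ,\\
\sfd_\tau A_j&=-(Dr_\eta)A_{j-1}=-D(r_\eta A_{j-1})+r_\eta DA_{j-1}\ .
\end{align*}
A product of $r$ with $A_{j-1}$ or $DA_{j-1}$ is $O(t^{3\alpha-1})$, so the right-hand sides tend to zero as distributions. The differences $(\sfb-\sfb_\tau)A_j$ and $(\sfd-\sfd_\tau)A_j$ are also $O(t^{3\alpha-1})$.

\medskip

\noindent (4): By \eqref{limitframe_eq}, the forms $\bar h_a$ and then $de_c$ are continuous on $U'$. So $X$ is of class $C^2$ there. On small balls in $U'$ the estimate \eqref{size_eq} therefore holds with $\frac34$ in place of $\alpha$, and $\frac34(2j-1)>j$ for $j\geq2$.
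\end{proof}

\noindent The forms $A_j$ also satisfy the trivial nonlinear identity $h_YA_j=0$. It has no direct meaning in the limit, because both factors are distributions. We recover a version of it by letting $Y$ depend on the frame in such a way that $h_Y$ becomes a multiple of an exact form.

\medskip

\noindent Fix $x_0\in U$ and let $\nu\defl N(x_0)$. Shrink $U$ around $x_0$ and decrease $t_0$ so that $\mu\defl N\cdot\nu\geq\frac12$ on $\hat U$. The \textbf{slope} $p\defl\nu-N/\mu$ takes values in $\nu^\perp$, and $N=(\nu-p)/|\nu-p|$. For $w\in\nu^\perp$ put
\[
s\defl w\cdot p\ ,\qquad v\defl w+s\nu\ ,\qquad Z_a\defl e_a\cdot v\ .
\]
Then $v\cdot N=0$, and at each point $w\mapsto Z$ is a linear isomorphism from $\nu^\perp$ to $\R^n$. The quantities $\mu,p,s,Z$ are smooth functions of the frame. At $t=0$ they belong to $C^\beta(U)$. We write $A_j(Z)$, $T_j(Z)$, $\Omega_Z$ and so on for the result of substituting $Z$ for $Y$.

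\begin{prop}
\label{nonlinear_prop}
Let $j\geq2$ and assume that $T_j\in C^\beta(U)$. Then for every $w\in\nu^\perp$,
\begin{equation}
\label{nonlinear_eq}
(w\cdot dp)\,T_j(Z)=0
\end{equation}
in the sense of (H1).
\end{prop}

\begin{proof}
We first compute on a slice $t>0$. Differentiating $v\cdot N=0$ and $Z_c=e_c\cdot v$ with the help of \eqref{frame_eq} gives
\[
\mu\,ds=h_Z\ ,\qquad DZ_\eta=\theta_Z+ds\,(e_c\cdot\nu)\eta_c\ .
\]
The last term disappears upon multiplication by $ds$. Thus for $i\geq1$,
\[
W_i\defl\mu^{-1}A_i(Z)=\frac1{(i-1)!}\,ds\,(DZ_\eta)^{i-1}\ .
\]
From $D^2Z_\eta=-\Omega_Z$ and $ds\,W_j=0$ we deduce
\[
DW_j=-\Omega_ZW_{j-1}\ ,\qquad D(sW_j)=-s\,\Omega_ZW_{j-1}\ .
\]
Apart from the outer operator $D$, each term here is a sum of smooth functions of the point and the frame times coefficients of $A_j$ or $A_{j-1}$. So both identities pass to the limit $t\downarrow0$. For $\bar W\defl\mu^{-1}T_j(Z)$ they give $D(s\bar W)=s\,D\bar W$. By assumption $\bar W\in C^\beta(U)$, so the Leibniz rule applies and shows that $ds\,\bar W=0$. Multiplication by $\mu$ gives \eqref{nonlinear_eq}.
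\end{proof}

\section{Curvature and ellipticity}
\label{algebra_sec}

\noindent Here we work in a single tangent space $V$ with the notation of Subsection~\ref{double_subsec}. Covectors such as $\zeta$ are written in the variables $\sigma$.

\subsection{Powers of even elements}
For elements of degree two, the next lemma is the injectivity statement of the linear Lefschetz theorem.

\begin{lem}
\label{power_lem}
Let $\Phi$ be an even element of an exterior algebra and let $B\neq0$ be homogeneous of degree $d$. If $\Phi^\ell B=0$ for some $\ell\geq1$, then $\Phi^{\ell+d}=0$.
\end{lem}

\begin{proof}
Let $\iota$ be the contraction with a vector. Applying $\iota$ to $\Phi^\ell B=0$ and multiplying by $\Phi$ gives
\[
\Phi^{\ell+1}\iota B=-\ell\,(\iota\Phi)\,\Phi^\ell B=0\ .
\]
After $d$ suitable contractions, $B$ becomes a nonzero scalar.
\end{proof}

\noindent For a symmetric bilinear form $k$ we put $k_a\defl k_{ac}\sigma_c$, and we also write $k$ for the even element $k_a\eta_a$. Diagonalization shows that $k^q\neq0$ if and only if $q\leq\rank k$. If $R$ is of Gauss type, then $\Omega_{ac}=\pm k_ak_c$, and therefore
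\begin{equation}
\label{gauss_eq}
\Omega_Y=\pm k_Yk\ ,\qquad R=\mp k^2\ .
\end{equation}

\subsection{Injectivity of the symbol}

\begin{prop}
\label{symbol_prop}
Let $1\leq j\leq m$ and assume that the curvature tensor on $V$ satisfies one of the conditions (a), (b), (c) of Theorem~\ref{regularity_thm}. If $A\in\cP_j$ and $\zeta\in V^*\setminus\{0\}$ satisfy
\[
\iota_YA=\sfb A=\sfd A=\Omega_YA=\zeta A=0\ ,
\]
then $A=0$.
\end{prop}

\begin{proof}
Choose a basis $v_0,\dots,v_{n-1}$ of $V$ such that $\zeta=\sigma_0$. Then $H\defl\ker\zeta$ is spanned by $v_1,\dots,v_{n-1}$. A subscript $H$ indicates that $\sigma_0$ and $\eta_0$ are set equal to zero. We do not restrict the variable $Y$. Define
\[
\iota'\defl\sum_{c\geq1}Y_c\iota_c\ ,\qquad\sfb'\defl\sum_{c\geq1}\sigma_c\iota_c\ ,\qquad\sfd'\defl\sum_{c\geq1}\sigma_c\frac\partial{\partial Y_c}\ ,\qquad\sfd''\defl\sum_{c\geq1}\eta_c\frac\partial{\partial Y_c}\ .
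\]
Since $\zeta A=0$, we can write
\[
A=\sigma_0(B+\eta_0C)\ ,
\]
where $B$ and $C$ contain neither $\sigma_0$ nor $\eta_0$. The element $B$ has degree $j-1$ both in $\sigma$ and in $\eta$. The remaining hypotheses imply
\[
\iota'B+Y_0C=0\ ,\qquad\sfb'B=0\ ,\qquad\sfd'B=0\ ,\qquad(\Omega_Y)_HB=0\ .
\]
By the first of these it suffices to show that $B=0$.

\medskip

\noindent Let $\sfb^*\defl\sum_{c\geq1}\eta_c\,\partial/\partial\sigma_c$. The commutator $[\sfb',\sfb^*]$ acts on a homogeneous element by its degree in $\sigma$ minus its degree in $\eta$. So these operators define a finite dimensional representation of $\mathfrak{sl}_2$, in which $B$ has weight zero and is killed by the raising operator $\sfb'$. Hence $\sfb^*B=0$. (This is the usual symmetry of a double form that satisfies the first Bianchi identity.) Since $[\sfb^*,\sfd']=\sfd''$, it follows that
\begin{equation}
\label{closed_eq}
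\sfd''B=0\ .
\end{equation}
Moreover $\sfd''(\Omega_Y)_H=R_H$. Applying $\sfd''$ to $(\Omega_Y)_HB=0$ therefore gives
\begin{equation}
\label{RB_eq}
R_HB=0\ .
\end{equation}
We distinguish three cases, which exhaust the hypotheses. In each of them Lemma~\ref{power_lem} is applied for a fixed value of $Y$.

\medskip

\noindent \emph{Case 1: condition (a) holds.} If $B\neq0$, then \eqref{RB_eq} and Lemma~\ref{power_lem} give $R_H^{2j-1}=0$. As $j\leq m$, this contradicts (a).

\medskip

\noindent \emph{Case 2: $R$ is of Gauss type with $\rank k\geq2j+1$.} Fix $Y$ with $k(Y,Y)\neq0$ and let $Y^\perp\defl\ker k_Y$. The rank of $k$ on $Y^\perp$ is at least $2j$. By \eqref{gauss_eq} we have $k_YkA=0$, so $kA$ vanishes when restricted to $Y^\perp$ in both $\sigma$ and $\eta$. The total degree of $A$ is $2j-1$. By Lemma~\ref{power_lem}, this restriction of $A$ itself vanishes. Because $\iota_YA=0$ and $V=\R Y\oplus Y^\perp$, it is enough to restrict in $\sigma$ alone, which means that $k_YA=0$. By continuity this holds for all $Y$.

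\medskip

\noindent It follows that $(k_Y)_HB=0$. Applying $\sfd''$ and using \eqref{closed_eq} we get $k_HB=0$. Since $\rank k_H\geq\rank k-2\geq2j-1$, Lemma~\ref{power_lem} shows that $B=0$.

\medskip

\noindent \emph{Case 3: $R$ is of Gauss type with $k$ semidefinite, $\rank k\geq2j$ and $j\geq2$.} We may assume that $k\geq0$. Choose for $v_0$ a minimum point of $v\mapsto k(v,v)$ on the affine hyperplane $\{\zeta=1\}$. Then $k(v_0,H)=0$. Consequently $\rank k_H\geq2j-1$ and $\iota'k_H=-(k_Y)_H$. By \eqref{gauss_eq} and \eqref{RB_eq},
\[
(k_Y)_Hk_HB=0\ ,\qquad k_H^2B=0\ .
\]
Applying $\iota'$ to the second equation and using the first, we find $k_H^2\,\iota'B=0$. The total degree of $\iota'B$ is $2j-3$, so $\iota'B=0$ by Lemma~\ref{power_lem}. Together with \eqref{closed_eq} this gives
\[
(\sfd''\iota'+\iota'\sfd'')B=0\ .
\]
The operator on the left multiplies each monomial by its total degree in $Y_1,\dots,Y_{n-1}$ and $\eta$. For the monomials of $B$ this degree is at least $j-1\geq1$. Hence $B=0$.
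\end{proof}

\section{Regularity and rigidity}
\label{rigidity_sec}

\subsection{Removing the highest defect}
We assume the hypotheses of Theorem~\ref{regularity_thm}. There is no loss in taking $\alpha<1$, and we keep the notation of Section~\ref{defect_sec}.

\begin{lem}
\label{gain_lem}
Let $1\leq j\leq m$ and assume that $T_i=0$ on $U$ for all $i>j$. Then $\Omega_YT_j=0$ and $T_j\in C^\beta(U)$. If $j=1$, then $T_1$ is smooth.
\end{lem}

\begin{proof}
Proposition~\ref{defect_prop}(1), applied with the indices $j+1$ and $j$, gives
\[
\Omega_YT_j=0\ ,\qquad DT_j=-\Omega_YT_{j-1}\in C^{\beta-1}(U)\ .
\]
On functions with values in $\cP_j$ consider the first order operator
\[
LT\defl\bigl(DT,\ \partial(\iota_YT),\ \partial(\sfb T),\ \partial(\sfd T),\ \partial(\Omega_YT)\bigr)\ ,
\]
where $\partial$ denotes the list of all first partial derivatives of all coefficients. It has smooth coefficients, and its principal symbol is injective by Proposition~\ref{symbol_prop}. By Proposition~\ref{defect_prop}(2) we have $LT_j=(-\Omega_YT_{j-1},0,0,0,0)$, which is zero if $j=1$. The lemma follows from (H2).
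\end{proof}

\begin{prop}
\label{induction_prop}
Let $2\leq j\leq m$ and assume that $T_i=0$ on $U$ for all $i>j$. Then $T_j=0$ on $U$.
\end{prop}

\begin{proof}
By Lemma~\ref{gain_lem}, $T_j$ is a function of class $C^\beta$. Hence the identities
\[
\iota_YT_j=\sfb T_j=\sfd T_j=\Omega_YT_j=0
\]
hold at every point. Assume that $A\defl T_j(x_0)\neq0$ for some $x_0\in U$, and let $p$ be the slope with respect to $\nu=N(x_0)$. By Proposition~\ref{nonlinear_prop}, the equation \eqref{nonlinear_eq} holds near $x_0$ for all $w$. Its left-hand side is a polynomial in $w$. Comparing coefficients turns it into a finite system $a_i\partial_ip=0$ with matrices $a_i$ of class $C^\beta$. The symbol of this system at $x_0$ in the direction $\zeta\neq0$ sends $\pi\in\nu^\perp$ to the polynomial
\[
w\mapsto(w\cdot\pi)\,\zeta A(Z)\ .
\]
By Proposition~\ref{symbol_prop} we have $\zeta A\neq0$. Since $w\mapsto Z$ is an isomorphism, this polynomial is nonzero for every $\pi\neq0$. So Lemma~\ref{rough_lem} applies and shows that $p$ is of class $C^{2\beta}$ near $x_0$. As $2\beta>1$, the normal $N$ is of class $C^1$ there. Proposition~\ref{defect_prop}(4) now gives $T_j(x_0)=0$, a contradiction.
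\end{proof}

\begin{proof}[Proof of Theorem~\ref{regularity_thm}]
The statement is local, so we work on a ball $U$ as above. The number $(2j-1)\alpha-j$ increases with $j$ and is positive for $j=m+1$. By Proposition~\ref{defect_prop}(3), $T_j=0$ for all $j>m$. Downward induction with Proposition~\ref{induction_prop} gives $T_j=0$ for all $j\geq2$. Then $T_1$, and hence each $\bar h_a$, is smooth by Lemma~\ref{gain_lem}. Now \eqref{limitframe_eq} is a linear system $dF^0=F^0\Psi$ with a smooth matrix $\Psi$ of one-forms. Its continuous solution $F^0$ is smooth. Since $dX=e_a\sigma_a$, so is $X$.
\end{proof}

\subsection{Rigidity and obstructions}
We use the classical theorem of Beez and Killing, see \cite[Chapter~VII, \S6]{KN}: two smooth isometric immersions of a connected $n$-manifold into $\R^{n+1}$ differ by an isometry of $\R^{n+1}$, provided the second fundamental form of one of them has rank at least three everywhere.

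\begin{proof}[Proof of Theorem~\ref{rigidity_thm}]
Let $m\defl\lfloor n/2\rfloor$. By the Gauss equation, the curvature of $M$ is of Gauss type with $k$ the second fundamental form, which is definite and has rank $n$. Condition (b) of Theorem~\ref{regularity_thm} holds if $n$ is odd, and condition (c) holds if $n$ is even. So the immersion is smooth, and the theorem of Beez and Killing applies.
\end{proof}

\noindent By the same argument, a smooth connected hypersurface whose second fundamental form has rank at least $2m+1$ everywhere is rigid in $C^{1,\alpha}$ for $\alpha>\frac{m+1}{2m+1}$, whatever its signature.

\begin{proof}[Proof of Corollary~\ref{obstruction_cor}]
(1): By Theorem~\ref{rigidity_thm}, the immersions in question preserve the Euclidean distance between points of $S^n$, and so do their uniform limits. For the second claim note that $\alpha_n\to\frac12$.

\medskip

\noindent For (2) and (3) recall that a smooth hypersurface of dimension $n\geq3$ cannot have negative sectional curvature. Indeed, among three principal curvatures there are two with nonnegative product.

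\medskip

\noindent (2): The curvature of hyperbolic space is of Gauss type with $k=g$ and the negative sign. As in the previous proof, a $C^{1,\alpha}$ isometric immersion would be smooth, which is impossible.

\medskip

\noindent (3): It remains to verify condition (a). Diagonalize the curvature operator and write $R=\sum_i\lambda_i\varphi_i(\sigma)\varphi_i(\eta)$, where the $\varphi_i$ form a basis of $\Lambda^2V^*$ and all $\lambda_i$ are nonzero of the same sign. Let $q\defl2m-1$. Every hyperplane contains a subspace of dimension $2q$, because $2q\leq n-1$. Let $\xi$ be a nonzero $2q$-vector of this subspace. The value of $R^q$ on $(\xi,\xi)$ is
\[
\sum_{i_1,\dots,i_q}\lambda_{i_1}\cdots\lambda_{i_q}\,\langle\varphi_{i_1}\cdots\varphi_{i_q},\xi\rangle^2\ .
\]
This is nonzero since the products $\varphi_{i_1}\cdots\varphi_{i_q}$ span $\Lambda^{2q}V^*$.
\end{proof}

\noindent The two restrictions in Theorem~\ref{rigidity_thm} have separate origins. The size estimate removes $T_{m+1}$ only if $\alpha>\frac{m+1}{2m+1}$, while Proposition~\ref{symbol_prop} removes $T_m$ only if $2m\leq n$. To reach the exponent $\frac12$ in a fixed dimension along these lines, one would need a different way to control the defects $T_j$ with $j>n/2$.

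\end{document}
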